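# Non-planar minimizers and monotone solutions of the fractional Allen–Cahn equation for every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $s\in(0,1)$ and every nondegenerate double-well potential $W$, the equation $(-\Delta)^su+W'(u)=0$ has a minimizer in $\mathbb R^8$ and a monotone solution in $\mathbb R^9$ that are not one-dimensional. In particular, Savin's rigidity theorem for nonlocal minimizers is sharp for all $s\in[\frac12,1)$, including the half-Laplacian.

## 1. Introduction

Let $W$ be smooth, with $W(\pm1)=W'(\pm1)=0<W''(\pm1)$ and $W>0$ on $(-1,1)$. We do not assume that $W$ is even. Put $\mathcal L=(-\Delta)^s$, with kernel $K(x)=c_{n,s}|x|^{-n-2s}$, and
$$E(u;\Omega)=\frac14\iint_{(\Omega^c\times\Omega^c)^c}K(x-y)\,(u(x)-u(y))^2+\int_\Omega W(u).$$
A *minimizer* is a function $u:\mathbb R^n\to[-1,1]$ that minimizes $E$ in every ball, among $[-1,1]$-valued functions with the same exterior values. It solves $\mathcal Lu+W'(u)=0$. The fractional De Giorgi problem asks in which dimensions minimizers, and monotone solutions, must be one-dimensional.

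**Theorem 1.** Let $s\in(0,1)$.

(a) There is a nonconstant $O(4)\times O(4)$-invariant minimizer in $\mathbb R^8$. It is therefore not one-dimensional.

(b) There is a minimizer $U$ in $\mathbb R^9$ with $\partial_9U>0$ that is not one-dimensional.

**Theorem 2.** For all sufficiently small $s$, (a) holds in $\mathbb R^7$ with the group $O(4)\times O(3)$, and (b) holds in $\mathbb R^8$.

We do not claim that $U\to\pm1$ as the last variable tends to $\pm\infty$.

### Previous results

For the Laplacian, (b) is due to del Pino, Kowalczyk and Wei [DKW], and (a) to Liu, Wang and Wei [LWW]. See also Lee and Sarnataro [LS].

For $s<1$, monotone solutions are one-dimensional when $n=2$ [CS, SiV], when $n=3$ [CC, DFV], and when $n=4$ and $s=\frac12$ [FS]. Minimizers are one-dimensional for $n\le7$ if $s\ge\frac12$ (Savin [S]) or if $s$ is slightly below $\frac12$ [DSV].

Counterexamples have been announced in two ranges of $s$.

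- In 2017, Chan, Liu and Wei [CLW] announced (a) and (b) for $s>\frac12$, as joint work with Dávila and del Pino. We know of no available proof.
- Gui, Qian, Wei and Zhao [GQWZ, §1.3] announce examples in $\mathbb R^7$ and $\mathbb R^8$ for $2s\le0.233\ldots$, and refer to preliminary manuscripts that we have not seen.

Theorem 1 covers every $s$ and every $W$. In the range $0.117\le s\le\frac12$, which contains the boundary reaction and Peierls–Nabarro models, we know of no earlier counterexample in any dimension, even an announced one. Theorem 2 is a by-product. It proves part of the announcement in [GQWZ] independently, and we claim no priority for it.

For $s\ge\frac12$ we use only published results. For $s<\frac12$ we also use a curvature inequality, (K6) below, from the preprints of del Pino and Wei [DW] (Theorem 1) and Palatucci [P] (Theorem 2).

### Method

We use the partial concentration compactness scheme that Bronsard, Neumayer, Novack and Skorobogatova [BNNS] introduced for clusters. One imposes a singular cone at a large scale $R$ and adds a confining potential that disappears locally as $R\to\infty$. One does not try to describe the minimizers at unit scale. One only excludes trivial limits, using a strict inequality for the cone.

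Here the trivial limits are $\pm1$. If they were the only limits, tuning the potential would produce two ordered minimizers of one functional, separated by a gap of diverging size. We show that this gap has finite Hardy norm. Its blow-down lies between two minimal surfaces, and every such gap has infinite Hardy norm. The last fact is a form of the strict minimality of Hardt and Simon [HS], which also enters [LWW]. Part (b) follows from (a) by a variant of the argument of Jerison and Monneau [JM].

## 2. Notation and quoted results

Put $\sigma=2s$. Throughout, either $n=8$, or $n=7$ and $\sigma$ is small. Set
$$\bar\sigma=\min(\sigma,1),\qquad \lambda=\frac{n+\sigma}2,\qquad \beta=\frac{n-2-\bar\sigma}2 .$$
Let $e(r)=r^{-\bar\sigma}$ if $\sigma\ne1$ and $e(r)=r^{-1}\log r$ if $\sigma=1$. Let $\varpi(r)=e(r)/r$.

We write $\operatorname{Per}$ for the fractional perimeter of order $\sigma$ if $\sigma<1$, and for the classical perimeter if $\sigma\ge1$. For $\sigma<1$ let $\mathbf H[F](x)=\mathrm{pv}\int K(x-y)(1_{F^c}-1_F)(y)\,dy$.

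For $x=(x^1,x^2)\in\mathbb R^4\times\mathbb R^{n-4}$ put
$$\tau=\cos\alpha\,|x^1|+\sin\alpha\,|x^2|,\quad z=\sin\alpha\,|x^1|-\cos\alpha\,|x^2|,\quad T=\nabla\tau,\quad N=\nabla z .$$
Here $\alpha$ is the unique angle for which the cone $\mathcal C=\{z>0\}$ is stationary for $\operatorname{Per}$ [DDW]. If $n=8$, then $\alpha=\pi/4$. The variable $z$ ranges over $I_\tau=[-\tau\cot\alpha,\tau\tan\alpha]$. On functions of $(\tau,z)$,
$$dx=c_1\tau^{n-2}\gamma_0(z/\tau)\,d\tau\,dz,\qquad\gamma_0(t)=(1+t\tan\alpha)^3(1-t\cot\alpha)^{n-5}.$$

Let $\mathcal S$ be the class of functions of $(|x^1|,|x^2|)$ that are nondecreasing in $|x^1|$ and nonincreasing in $|x^2|$. They satisfy $|u_\tau|\le Cu_z$. A set $F$ whose indicator is in $\mathcal S$ has the form $\{z>f(\tau)\}$, with a uniformly Lipschitz *profile* $f(\tau)\in I_\tau$.

**(K1)** Bounded entire solutions of $\mathcal Lu=g(x,u)$ with $g$ Lipschitz have uniformly Hölder gradients, and are smooth where $g$ is smooth [Sil]. Locally uniform limits of minimizers are minimizers. For $c>0$, the kernel of $(\mathcal L+c)^{-1}$ is positive, integrable and $O(|x|^{-n-\sigma})$ [FLS].

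**(K2)** There is an increasing solution $U_0$ on $\mathbb R$ with limits $\pm1$, unique up to translation. It has $U_0'>0$ and is a minimizer in every dimension [CS, PSV]. Bounded monotone solutions in $\mathbb R^2$ are one-dimensional [CS, SiV]. The only constant minimizers are $\pm1$. Hence every nonconstant monotone one-dimensional minimizer is $U_0$ up to a rigid motion.

**(K3)** Let $u_j$ minimize $E+\int p_j(x,u)\,dx$, let $r_j\to\infty$, and suppose $p_j(r_jx,t)/e(r_j)\to p(x,t)$ locally uniformly, with $p$ continuous. Then a subsequence of $u_j(r_j\cdot)$ converges in $L^1_{loc}$ to $1_F-1_{F^c}$, where $F$ locally minimizes $c\operatorname{Per}(F)+\int_F(p(x,1)-p(x,-1))\,dx$.

Savin and Valdinoci [SV] prove this for $p_j=0$. After rescaling, the extra term is bounded and continuous under $L^1$ convergence, so their proof applies unchanged.

**(K4)** Minimizing sets satisfy density estimates and a monotonicity formula, and they are smooth where they are flat. For $\sigma<1$ see [CRS, BFV]. In that case also $\mathbf H[F]\ge0$ at boundary points with an interior tangent ball.

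The only nontrivial minimizing cone in $\mathcal S$ is $\mathcal C$, by the uniqueness of $\alpha$. So a nontrivial minimizing set $F\in\mathcal S$ blows down to $\mathcal C$, and its profile is $o(\tau)$ and smooth for large $\tau$. If $0\in\partial F$, its blow-up is also $\mathcal C$, and the monotonicity formula gives $F=\mathcal C$.

**(K5)** Let $\sigma\ge1$. Then $\mathcal C$ is minimizing. Every other invariant minimizing set that blows down to $\mathcal C$ is bounded by a leaf of the Bombieri–De Giorgi–Giusti foliation. The leaf lies on one side of the cone, and $|f(\tau)|\sim c\tau^{-2}$ with $c>0$ [BDG, HS, SS].

**(K6)** Let $\sigma<1$ and $G=|x|^2(\sin^2\alpha\,|x^1|^2-\cos^2\alpha\,|x^2|^2)$, so that $G\asymp z\tau^3$. Then $\mathcal C$ is minimizing, and
$$-\operatorname{sgn}G(x)\ \mathbf H[\{G>G(x)\}](x)\ge c\,|G(x)|\,|x|^{-4-\sigma}.$$
For $n=8$ this is [DW, Theorem 1.1 and Lemma 3.1]. For $n=7$ and small $\sigma$ see [P, Theorem 1.1]; the strict inequality is obtained there in the proof of Proposition 2.2.

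## 3. Moving level sets

Let $\Xi\subset[-2,2]$ be an interval. Let $f_0(\tau,\xi),f_1(\tau,\xi)\in I_\tau$ be uniformly Lipschitz in $\tau$ and nondecreasing in $\xi\in\Xi$. For $\theta\in[0,1]$ put
$$\eta=f_1-f_0,\qquad f_\theta=f_0+\theta\eta,\qquad u_\theta=\inf\Xi+\int_\Xi1_{\{z>f_\theta(\tau,\xi)\}}\,d\xi .$$

For $P=(\tau,\xi)$ let $p=(\tau,f_\theta(P))$. A prime on a function of $P$ denotes its value at a second point $P'$. Suppressing $\theta$, define
$$d\nu=\tau^{n-2}d\tau\,d\xi,\quad\gamma=\gamma_0(f_\theta/\tau),\quad d\mu=\gamma\,d\nu,\quad k(P,P')=c_1\langle K(x-y)\rangle .$$
Here $x$ has coordinates $p$, and $\langle\cdot\rangle$ is the average over the orbit of points $y$ with coordinates $p'$. The kernel $k$ is symmetric. With $d_i=1-\frac{x^i\cdot y^i}{|x^i||y^i|}$, put
$$V(P)=c_1\int\Big\langle K(x-y)\big[d_1\sin^2\alpha+d_2\cos^2\alpha-(d_1-d_2)\sin\alpha\cos\alpha\,\partial_\tau f_\theta(P')\big]\Big\rangle\,d\mu' .$$

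We use these objects only when $|f_\theta(P)|/\tau$ is small. Call a pair *near* if $\frac12\le\tau'/\tau\le2$, and *far* otherwise. Since $|x-y|^2=|p-p'|^2+2\sum_i|x^i||y^i|d_i$, integration over the orbit gives
$$k\asymp\tau^{2-n}|p-p'|^{-2-\sigma}\ \text{ (near)},\qquad k\le C\max(\tau,\tau')^{-2\lambda}\ \text{ (far)}.\tag{1}$$
In the same way, the level $\xi'$ contributes at most $C\,\Gamma(P,\xi')\,d\xi'$ to $|V(P)|$, where
$$\Gamma(P,\xi')=\tau^{-2}\int_{\tau/2}^{2\tau}|p-p'|^{-\sigma}d\tau' .$$

**Lemma 3.** Suppose $f_0,f_1$ are smooth near $P$, with $\partial_\xi f_i>0$ there. Then
$$\frac d{d\theta}\big[\mathcal Lu_\theta(\tau,f_\theta(P))\big]=-\,\mathrm{pv}\!\int k\,(\eta-\eta')\,d\mu'+V\eta.\tag{2}$$
If instead $\sigma<1$, $\Xi=[-1,1]$, and the $f_i$ are independent of $\xi$ and smooth near $\tau$, then (2) holds with $\mathbf H[\{z>f_\theta\}]$ in place of $\mathcal Lu_\theta$.

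*Proof.* Put $\psi=N\cdot\nabla u_\theta$. The definition of $u_\theta$ gives
$$\psi\,dy=c_1d\mu,\qquad\partial_\theta u_\theta=-\eta\psi,\qquad\nabla u_\theta=(N-\partial_\tau f_\theta\,T)\psi .$$
These identities hold classically near $x$. Elsewhere, where the kernel is smooth, they hold level by level in the sense of measures. The derivative in (2) is therefore
$$-\mathcal L(\eta\psi)(x)+\eta(x)N(x)\cdot\mathcal L\nabla u_\theta(x)=\mathrm{pv}\!\int K(x-y)\big[\eta(y)\psi(y)-\eta(x)N(x)\cdot\nabla u_\theta(y)\big]dy .$$
This is the right side of (2), because $V=\int K(x-y)(N(y)-N(x))\cdot\nabla u_\theta(y)\,dy$. For sets, (2) is the first variation formula for $\mathbf H$ [DDW, Appendix B], with velocity $\eta N$. ∎

For $\sigma<1$, fix a unit vector $x\in\partial\mathcal C$ and put $\mathsf A=\int_{\partial\mathcal C}K(x-y)(1-N(x)\cdot N(y))\,d\mathcal H^{n-1}(y)>0$. Consider a limit in which $f_\theta(P)/\tau\to0$ and $|\Xi|\to2$. Suppose that $f_\theta(\tau t,\xi')/\tau\to0$ locally uniformly in $t>0$, outside a set of levels of vanishing measure. Then
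$$\tau^{1+\sigma}V(P)\to2\mathsf A.\tag{3}$$
Indeed, the rescaled slopes tend weakly-$*$ to zero, and the rescaled kernels converge with the integrable majorant $C|t-1|^{-\sigma}(1+t)^{-2}$.

## 4. Minimizing sets have infinite Hardy norm

**Proposition 4.** Let $F\in\mathcal S$ be a minimizing set other than $\emptyset$, $\mathbb R^n$ and $\mathcal C$, with profile $f$. Then $F\supset\mathcal C$ or $F\subset\mathcal C$, and
$$\int_1^\infty f^2\tau^{2\beta-1}d\tau=\infty .$$

*Proof.* For $\sigma\ge1$ this follows from (K5). Let $\sigma<1$.

**Step 1: barriers.** *If $\limsup_{\tau\to\infty}\tau^3f\le0$, then $F\supset\mathcal C$.* Otherwise $G$ attains a positive maximum $t$ on $\overline{F^c}$, at a point $x\in\partial F$. Then $\{G>t\}\subset F$, so (K4) and (K6) give
$$0\le\mathbf H[F](x)\le\mathbf H[\{G>t\}](x)<0,$$
a contradiction. Symmetrically, $\liminf\tau^3f\ge0$ implies $F\subset\mathcal C$.

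**Step 2: radial Jacobi fields.** The Jacobi equation on the cone is
$$\mathrm{pv}\!\int_{\partial\mathcal C}K(x-y)\big(g(|x|)-g(|y|)\big)\,d\mathcal H^{n-1}(y)-\mathsf A|x|^{-1-\sigma}g(|x|)=0.\tag{4}$$
For $v(t)=e^{\beta t}g(e^t)$ it becomes a convolution equation $\mathcal Jv=0$. For $|\operatorname{Re}\zeta|<\lambda$ we have $\mathcal Je^{\zeta t}=\Lambda(\zeta)e^{\zeta t}$, where
$$\Lambda(\zeta)=\int_{\mathbb R}\mathcal K(t)(\cosh\beta t-\cosh\zeta t)\,dt-\mathsf A,\qquad\mathcal K(t)=c_{n,s}\int_{\Sigma}(2\cosh t-2x\cdot y)^{-\lambda}dy .$$
Here $\Sigma=\partial\mathcal C\cap\mathbb S^{n-1}$ and $x\in\Sigma$.

The generating function of the Gegenbauer polynomials gives $\mathcal K(t)=\sum_{j\ge0}b_je^{-\lambda_j|t|}$, with $\lambda_j=\lambda+j$ and $b_j=c_{n,s}\int_\Sigma C_j^\lambda(x\cdot y)\,dy$. Since $\lambda\ge\frac{n-2}2$, the kernel $C_j^\lambda(x\cdot y)$ is positive semidefinite on $\mathbb S^{n-1}$, by Gegenbauer's connection formula and Schoenberg's theorem. Averaging over $x\in\Sigma$ shows that $b_j\ge0$. Thus
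$$\Lambda(\zeta)=\Lambda(0)-\sum_j\frac{2b_j}{\lambda_j}\,\frac{\zeta^2}{\lambda_j^2-\zeta^2}.$$
So $\Lambda(\zeta)$ is real only when $\zeta^2$ is real, and it is strictly decreasing in real $\zeta^2$.

As $t\downarrow0$, the profile of $\{G>t\}$ divided by $t$ is bounded by $C\tau^{-3}$, and converges locally smoothly to a positive multiple of $\tau^{-3}$. Integrate (2) between the cone and this profile, divide by $t$, and use (K6). This gives $\Lambda(3-\beta)>0$. Also $\Lambda(\beta)=-\mathsf A<0$. Hence
$$\Lambda(0)>0,\tag{5}$$
and the only zeros of $\Lambda$ in the strip are simple zeros $\pm\zeta_0$, with $0<3-\beta<\zeta_0<\beta$.

Fix $q\in(3,\beta+\zeta_0)$ and let $\Upsilon(t)=\max(t^{-q},t^{1+\sigma/2})$. We claim that *every continuous weak solution of (4) with $|g|\le\Upsilon$ is a multiple of $\tau^{\zeta_0-\beta}$.*

We have $|v|\le e^{n|t|/2}$. Mollify $v$, and split it smoothly as $v_++v_-$ with $v_\pm$ supported in $\{\pm t\ge-1\}$. The function $\mathcal Jv_+=-\mathcal Jv_-$ and all its derivatives are $O(e^{-\lambda|t|})$. Its two-sided Laplace transform $\Psi$ is therefore holomorphic in the strip and decays rapidly on vertical lines.

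For $c\in(\frac n2,\lambda)$, the transform of $v_\pm$ on $\operatorname{Re}\zeta=\pm c$ is $\pm\Psi/\Lambda$. Since $\mathcal K\asymp|t|^{-2-\sigma}$ near $0$, we have $\operatorname{Re}\Lambda\to\infty$ as $|\operatorname{Im}\zeta|\to\infty$, uniformly for $|\operatorname{Re}\zeta|\le c$. Inversion and the residue theorem give $v=c_+e^{\zeta_0t}+c_-e^{-\zeta_0t}$. The bound at $-\infty$ forces $c_-=0$. Removing the mollification proves the claim.

**Step 3: blow-down of $f$.** Put $M(r)=\sup_\tau|f(\tau)|/\Upsilon(\tau/r)$ and $g_r(t)=f(rt)/M(r)$, so that $|g_r|\le\Upsilon$. Integrate (2) between the profiles $0$ and $f$. On any compact subset of $(0,\infty)$ and for large $r$, this gives
$$\mathrm{pv}\!\int a_r(t,t')\big(g_r(t)-g_r(t')\big)\,dt'=V_r(t)g_r(t).$$
By (1), on compact sets $a_r\asymp|t-t'|^{-2-\sigma}$ and $a_r(t,t')/a_r(t',t)=1+O(|t-t'|)$. Away from the diagonal, $a_r\le Ct'^{\,n-2}(1+t')^{-2\lambda}$, which is integrable against $\Upsilon$. By (3) and $f=o(\tau)$, the coefficients converge to those of (4), up to a common factor.

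Test the equation with $\chi^2g_r$, where $\chi$ is a cutoff. The antisymmetric part of $a_r$ is absorbed by Cauchy–Schwarz, because $|t-t'|^{-\sigma}$ is locally integrable. So $g_r$ is bounded in $H_{loc}^{(1+\sigma)/2}$, hence precompact in $C_{loc}$, and its limits solve (4). By Step 2,
$$f(rt)=f(r)\,t^{\zeta_0-\beta}+o(M(r))\quad\text{as }r\to\infty,\text{ uniformly for }t\in[\tfrac12,2].\tag{6}$$

Let $\tau_r$ attain the supremum defining $M(r)$. Since $F\ne\mathcal C$, Step 1 shows that $\tau^q|f|$ is unbounded, so $\tau_r\to\infty$. Since $\Upsilon$ is submultiplicative, $M(\tau_r)=|f(\tau_r)|$. Thus (6) gives $f(\tau_rt)/f(\tau_r)\to t^{\zeta_0-\beta}$.

If $\tau_r\ge2r$, the point $\tau_r/2$ would give a larger quotient in $M(r)$. If $\tau_r\le r/2$, the point $2\tau_r$ would. Hence $r/\tau_r\in[\frac12,2]$ and $|f(r)|\ge cM(r)>0$ for large $r$.

So $f$ eventually has one sign, and Step 1 gives the inclusion. Finally, (6) now says that $f(rt)/f(r)\to t^{\zeta_0-\beta}$. As $\zeta_0>0$, the integral diverges. ∎

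## 5. The confined problem and the proof of (a)

Let $\vartheta=\bar\sigma/(2n)$ and $h(t)=\operatorname{sgn}(t)\,|t|^\vartheta/(1+|t|^\vartheta)$. Let $h_R$ be $h(\cdot/R)$ mollified at unit scale. For large $R$ and $|a|\le1$ define
$$E_{R,a}(u)=E(u)+e(R)\int\big(u^2-(h_R(z)+a)u\big)\,dx .$$
Its minimizers solve
$$\mathcal Lu=g(z,u):=-W'(u)+e(R)\big(h_R(z)+a-2u\big),\tag{7}$$
because $g(z,1)\le0\le g(z,-1)$.

**Lemma 5.** For rational $a\in[-1,1]$ there are minimizers $u_{R,a}\in\mathcal S$ of $E_{R,a}$, nondecreasing in $a$.

*Proof.* For small $c>0$, the truncations of $z\pm c(L-\tau)_+$ to $[-1,1]$ belong to $\mathcal S$ and agree outside a compact set. Minimize between these two obstacles.

The inequality $E(u\wedge v)+E(u\vee v)\le E(u)+E(v)$ shows that minimizers for different values of $a$ are ordered.

Now polarize [BS] across a hyperplane $\{\mathbf e\cdot x^1=t\}$ with $t>0$, putting the larger value on the side away from the origin. This respects the obstacles and does not increase $E$ or $\int u^2$. It strictly decreases the $h_R$ term unless it leaves $u$ unchanged. So every minimizer is unchanged. The same holds in $x^2$, with the smaller value on the far side.

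Let $L\to\infty$ along a diagonal sequence. The limits are continuous minimizers fixed by all these polarizations, so they lie in $\mathcal S$. ∎

**Lemma 6.** Let $R\to\infty$, and let $u_R$ minimize $E_{R,a_R}$.

(i) If $a_R=a\ne0$ is fixed, then $u_R(R\cdot)\to\operatorname{sgn}a$ in $L^1(B_t)$ for some $t>0$.

(ii) If $a_R\to0$ and $\liminf r/R>0$, then $u_R(r\cdot)\to\operatorname{sgn}z$ in $L^1_{loc}$.

*Proof.* By (K3), a limit $F$ at scale $R$ minimizes $\operatorname{Per}(F)-c\int_F(h(z)+a)$, where $a=\lim a_R$. Suppose $a\ge0$. Choose $x_0$ with $h(z(x))+a\ge h(z(x-x_0))$ for all $x$. We may take $x_0=0$, and any small $x_0$ if $a>0$.

Put $A=(\mathcal C+x_0)\setminus F$ and $I(L)=\int_{A\cap B_L}h(z(x-x_0))\,dx$. Compare $F$ with $F\cup(A\cap B_L)$, compare $\mathcal C+x_0$ with $(\mathcal C+x_0)\setminus(A\cap B_L)$, and add the two inequalities. This bounds $I(L)$ by $C\int_{A\cap B_L}\int_{B_L^c}K$ if $\sigma<1$. If $\sigma\ge1$, it bounds $I(L)$ by $C\mathcal H^{n-1}(A\cap\partial B_L)$ for a.e. $L$.

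Average over radii in $[L,2L]$, and treat the set $\{0<z(x-x_0)<L^{-n}\}$ separately. For $L\ge1$ we get
$$I(L)\le CL^{-\bar\sigma}|A\cap B_{2L}|\le CL^{-1}+CL^{-\bar\sigma/2}I(2L).$$
Iterating from $I(L)\le CL^n$ gives $I(L)\to0$. Hence $F\supset\mathcal C+x_0$. The case $a\le0$ is symmetric. This proves (i), and (ii) when $r/R$ is bounded.

If $r/R\to\infty$, compare $u_R$ in $B_{Lr}$ with the truncation of $z$, joined to $u_R$ across a shell of unit width. The competitor has $E\le C_Lr^ne(r)=o(r^ne(R))$. So $v=u_R(r\cdot)$ satisfies $\int_{B_L}W(v)\to0$ and $\limsup\int_{B_L}(v^2-v\operatorname{sgn}z)\le0$. This gives (ii). ∎

The main estimate is proved in Section 6.

**Proposition 7 (gap estimate).** There are $\delta,C>0$ such that the following holds for all sufficiently large $R$ and $\rho$. Let $u^-\le u^+$ be minimizers in $\mathcal S$ of the same $E_{R,a}$, with
$$|u^\pm-\operatorname{sgn}z|\le\delta\quad\text{on }\{\tau\ge\delta\rho,\ |z|\ge\delta\tau\}.\tag{8}$$
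Then
$$\int_\rho^\infty\Big(\int_{I_\tau}(u^+-u^-)\,dz\Big)^2\varpi(\tau)\,\tau^{n-2}\,d\tau\le C\rho^ne(\rho).$$

**Proof of part (a) of Theorems 1 and 2.** Suppose that $\pm1$ are the only minimizers of $E$ in $\mathcal S$.

Let $D_u^\pm(r)$ be the mean of $(1\mp u)/2$ over $B_r$. Fix $d_0<\frac14$ smaller than the volume fractions of $\mathcal C$ and $\mathcal C^c$. Take it so small that a minimizing set with $|B_1\setminus F|\le d_0|B_1|$ contains $B_{1/2}$.

By (K3) and compactness, there are $r_0,t_0$ with the following property. For any minimizer $u$ of $E_{R,a}$ and any $r\in[r_0,t_0R]$, the bound $D_u^\pm(r)\le d_0$ implies $D_u^\pm\le d_0/2$ on $[r/4,r/2]$. Iterating,
$$D_u^\pm(r)\le d_0\quad\Longrightarrow\quad D_u^\pm\le d_0/2\ \text{ on }[r_0,r/2].\tag{9}$$

*The two minimizers.* Let $a_R=\inf\{a:D^+_{u_{R,a}}(r_0)\le\frac12\}$. Lemma 6(i) and (9) give $a_R\to0$. Let $u_R^+$ and $u_R^-$ be the limits of $u_{R,a}$ as $a\downarrow a_R$ and $a\uparrow a_R$. They are ordered minimizers of $E_{R,a_R}$ in $\mathcal S$, with $D^\pm_{u_R^\pm}(r_0)\le\frac12$. Their local limits as $R\to\infty$ minimize $E$. By our assumption, $u_R^\pm\to\pm1$ locally.

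Let $\rho_R^\pm$ be the first radius $r\ge r_0$ with $D^\pm_{u_R^\pm}(r)=d_0$. Then $\rho_R^\pm\to\infty$, and $\rho_R^\pm/R\to0$ by Lemma 6(ii).

*Larger scales.* We claim that
$$u_R^\pm(r\cdot)\to\operatorname{sgn}z\ \text{ in }L^1_{loc}\quad\text{whenever }r/\rho_R^\pm\to\infty.\tag{10}$$
By Lemma 6(ii) we may assume $r/R\to0$. Any limit is then a minimizing set $F\in\mathcal S$. If $0\notin\partial F$, then (9) makes $D^+$ or $D^-$ at most $d_0/2$ at the radius $\rho_R^\pm$. But their values there are $d_0$ and $1-d_0$. So $0\in\partial F$, and $F=\mathcal C$ by (K4).

Put $\rho_R=\max(\rho_R^+,\rho_R^-)$. Functions in $\mathcal S$ are monotone in an open cone of directions of the $(\tau,z)$ plane. Hence the convergence in (10) is uniform on $\{\tau=1,|z|\ge\delta\}$. It follows that (8) holds with $\rho=L\rho_R$, for some fixed $L\ge1$ and all large $R$.

*The contradiction.* Along a subsequence, $u_R^\pm(\rho_R\cdot)$ converge to minimizing sets $F^\pm\in\mathcal S$, with profiles $f^\pm$. If $\rho_R^+/\rho_R\to0$, then $F^+=\mathcal C$. Otherwise $F^+$ is nontrivial and contains a neighbourhood of $0$. In both cases $F^+\supset\mathcal C$, by Proposition 4. Likewise $F^-\subset\mathcal C$. At least one of the two sets differs from $\mathcal C$, so Proposition 4 gives
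$$\int_L^\infty(f^--f^+)^2\tau^{2\beta-1}d\tau=\infty .$$
On the other hand, $\varpi(\rho_Rt)\ge\varpi(\rho_R)t^{-1-\bar\sigma}$ for $t\ge1$. So Proposition 7 and Fatou's lemma show that this integral is finite.

Hence $\mathcal S$ contains a nonconstant minimizer of $E$. ∎

## 6. Proof of the gap estimate

A constant $\kappa\in(0,1]$, depending only on $n,s,W$, is fixed in Step 4. We write $o(1)$ for quantities that tend to zero, uniformly in everything else, when first $R,\rho\to\infty$ and then $\delta\to0$. Constants $C$ are independent of $\delta,R,\rho$. Constants $C_\delta$ may depend on $\delta$.

### Step 1. The displacement between level sets

We first tilt $u^\pm$, in order to control the levels close to $\pm1$. Let $m_0$ be smooth and odd, zero on $[0,1]$, convex on $[0,\infty)$, and of slope $1$ on $[2,\infty)$. Put
$$m=(\rho+\tau)^{-\sigma/2}\,m_0\Big(\frac z{\delta\tau}\Big)+\kappa\,\varpi(\rho+\tau)\,z .$$
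For large $\rho$:

- $|m|\le C_\delta(\rho+\tau)^{-\sigma/2}\le\delta$, $m_z>0$, and $|m_\tau|\le Cm_z$;
- $m_z\ge(\rho+\tau)^{-1-\sigma/2}$ where $|z|\ge2\delta\tau$;
- $|\nabla\mathcal Lm|\le C_\delta\tau^{-1-3\sigma/2}=o(1)\varpi(\tau)$ where $\tau\ge\rho$ and $|z|\le4\delta\tau$.

Let $\Xi=[-1-\delta,1+\delta]$. Let $f_0(\cdot,\xi)\le f_1(\cdot,\xi)$ be the profiles of $\{u^++m>\xi\}$ and $\{u^-+m>\xi\}$. They are uniformly Lipschitz in $\tau$, and we use the notation of Section 3. With $w=u^+-u^-$,
$$0\le\eta\le C\tau,\qquad\int_\Xi\eta\,d\xi=\int_{I_\tau}w\,dz.\tag{11}$$
By (8), $|f_\theta|\le\delta\tau$ whenever $|\xi|\le1-\delta$ and $\tau\ge\delta\rho$.

Since $W''>0$ near $\pm1$, we have $(\mathcal L+c)w\le Cw\,1_{\{\tau<\delta\rho\}\cup\{|z|<\delta\tau\}}$ for some $c>0$. By (K1) and (11),
$$w\le C_\delta\int(\tau+\tau')^{-2\lambda}\eta'\,d\nu'\quad\text{where }\tau\ge\rho,\ |z|\ge2\delta\tau .$$
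Define $b=b_1+b_2$ by
$$b_1(\tau)=C_\delta(\rho+\tau)^{1+\sigma/2}\int(\rho+\tau+\tau')^{-2\lambda}\eta'\,d\nu',\qquad b_2(\tau)=C\rho\,(1+\tau/\rho)^{-2n},$$
with large constants. Then $|\tau\partial_\tau b|\le Cb$. Also $b_2\ge\eta$ for $\tau\le4\rho$, and $b_1\le C_\delta\tau^{1-\sigma/2}\le\delta\tau$ for $\tau\ge\rho$.

On the segment $[f_0,f_1]$ we have $u^-+m\le\xi\le u^++m$. So any subinterval has length at most $\sup w/\inf m_z$, both taken over that subinterval. For $\tau\ge\rho$, each of the two parts of $[f_0,f_1]$ in $\{|z|\ge2\delta\tau\}$ therefore has length at most $b_1/2$. Consequently $\eta\le5\delta\tau$ for $\tau\ge\rho$, and
$$v:=(\eta-b)_+\quad\text{is supported in}\quad\mathcal G=\{\tau\ge4\rho,\ |f_0|\le3\delta\tau,\ |f_1|\le3\delta\tau\}.$$

Where $\tau\ge\rho$ and $|f_\theta|\le4\delta\tau$, both $f_i$ are smooth and $\partial_\xi f_i\ge c$, by the gradient bound in (K1). Thus $|p-p'|\ge c(|\tau-\tau'|+|\xi-\xi'|)$ for $P\in\mathcal G$. It follows that on $\mathcal G$
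$$\Gamma(P,\xi')\le C\varpi(\tau)\,|\xi-\xi'|^{-\sigma/2},\qquad|V|+\int_{\rm near}k\,\frac{|p-p'|^2}{\tau^2}\,d\mu'\le C\varpi.\tag{12}$$

### Step 2. A linear equation for $\eta$

Both functions $\tilde u=u^\pm+m$ solve $\mathcal L\tilde u=\Theta(x,\tilde u)$, where $\Theta(x,\xi)=g(z,\xi-m)+\mathcal Lm$. Integrating (2) gives, on $\mathcal G$,
$$\int_0^1\Big[\mathrm{pv}\!\int k(\eta-\eta')\,d\mu'+(\Theta_z-V)\eta\Big]d\theta=0.\tag{13}$$
Here, at the point $p$,
$$\Theta_z=e(R)\,\partial_zh_R+\big(W''(\xi-m)+2e(R)\big)m_z+\partial_z\mathcal Lm .$$
The value $\xi-m$ lies between $u^-(p)$ and $u^+(p)$. So $W''(\xi-m)>0$ on the support of the first term of $m$. Hence there are $\xi_1\in(0,1)$ and $c,C>0$, independent of $\kappa$, such that
$$\Theta_z\ge e(R)\,\partial_zh_R+\big(c\kappa\,1_{|\xi|\ge\xi_1}-C\kappa\,1_{|\xi|<\xi_1}-o(1)\big)\varpi.\tag{14}$$

### Step 3. Flatness at unit scale when $\sigma\ge1$

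Let $\sigma\ge1$, so that $n=8$, and let $Z=U_0^{-1}$. We claim that for each fixed $\xi_0<1$,
$$\partial_\tau f_\theta=o(1),\qquad\partial_\xi f_\theta=\partial_\xi Z+o(1)\qquad(\tau\ge2\rho,\ |\xi|\le\xi_0).\tag{15}$$

Let $u=u^\pm$. Consider translates of $u$ centred at points with $\tau\ge\rho$ at which $|u|$ stays away from $1$. As $R,\rho\to\infty$, they subconverge in $C^1_{loc}$ to nonconstant monotone minimizers of two variables. By (K2), these are rotated copies of $U_0$. Since $m$ is $C^1$-small, it remains to show that their normal is $N+o(1)$.

Put $\psi=u_z$. Then $\psi>0$ where $x^1,x^2\ne0$. Indeed, at a zero of $\psi$ we would have $\nabla u(x)=0$, and (7) would give $\int K(x-y)N(x)\cdot\nabla u(y)\,dy=-e(R)\partial_zh_R<0$. But reflecting $y^i$ across $(x^i)^\perp$ in the $i$-th term shows that this integral is nonnegative.

Let $\omega=u_\tau/\psi\in[-1,1]$. Differentiating (7) at $x$ in the direction $T(x)-\omega(x)N(x)$ gives, for $|z|\le\tau/2$,
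$$\mathrm{pv}\!\int K(x-y)\big(\omega(x)-\omega(y)\big)\psi(y)\,dy+e(R)\,\partial_zh_R\,\omega(x)=O\Big(\int K(x-y)(d_1+d_2)\psi(y)\,dy\Big).$$
The right side is $O(\varpi)$, because $d_i\le C\min(1,|x-y|^2/\tau^2)$ and $\int_{B_t(x)}\psi\le C\min(t^n,t^{n-1})$.

Fix $r\ge2\rho$. Multiply by $\chi^2\omega\psi$, where $\chi$ is a cutoff at scale $r$ equal to $1$ on $\{r\le\tau\le3r,\ |z|\le\tau/4\}$. The $h_R$ term has a good sign, so
$$\iint K(x-y)\psi(x)\psi(y)\big((\chi\omega)(x)-(\chi\omega)(y)\big)^2\le C\varpi(r)r^{n-1}.$$

Let $f(\tau,\xi)$, $|\xi|\le\frac12$, be the level curves of $u$. They lie within a bounded distance of each other. Put $\bar\omega(\tau)=-\int_{-1/2}^{1/2}\partial_\tau f\,d\xi$, which is the mean of $\omega$ over these levels. By (1) and Jensen's inequality,
$$\int_1^{\sqrt r}\frac{Q(y)}{y^{\sigma}}\,dy\le Ce(r),\qquad Q(y)=\int_r^{2r}\Big|\frac{\bar\omega(\tau+y)-\bar\omega(\tau)}y\Big|^2d\tau .$$
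So there are $y_1\in[1,2]$ with $Q(y_1)\le Ce(r)$ and $y_2\in[1,\sqrt r]$ with $Q(y_2)\le C/r$.

Let $\omega_y(\tau)$ be the mean of $\bar\omega$ on $[\tau,\tau+y]$, so that $Q(y)=\int_r^{2r}|\partial_\tau\omega_y|^2$. On $[r,r+\sqrt\delta\,r]$, the function $\omega_{y_2}$ has oscillation $O(\delta^{1/4})$. Its mean there is $O(\sqrt\delta)$, because $|f|\le\delta\tau$. So $\omega_{y_2}=o(1)$ on that interval.

On $[r,r+y_2]$, the function $\omega_{y_1}$ has oscillation at most $C(\sqrt r\,e(r))^{1/2}=o(1)$. Its mean there equals the mean of $\omega_{y_2}$ on $[r,r+y_1]$. Hence $\omega_{y_1}(r)=o(1)$. This identifies the normal and proves (15).

### Step 4. A Hardy inequality

Put $\mathcal D(\varphi_1,\varphi_2)=\frac12\iint k(\varphi_1-\varphi_1')(\varphi_2-\varphi_2')\,d\mu\,d\mu'$ and $\mathcal D(\varphi)=\mathcal D(\varphi,\varphi)$. We claim that, for Lipschitz $\varphi$ with compact support in $\mathcal G$,
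$$\mathcal D(\varphi)-\int V\varphi^2d\mu\ge\int\big(c\,1_{|\xi|<\xi_1}-o(1)\big)\varpi\varphi^2\,d\mu,\tag{16}$$
with $c>0$ independent of $\kappa$.

We use the classical ground state inequality. Let $\hat k\ge0$ be symmetric, with $\hat k\le k\gamma\gamma'$ whenever one of the two points is in $\mathcal G$. From $(a-b)^2\ge(1-t)a^2+(1-t^{-1})b^2$ we obtain
$$\mathcal D(\varphi)\ge\int Y\varphi^2d\nu,\qquad Y(P)=\int\hat k\,\big(1-(\tau/\tau')^\beta\big)\,d\nu' .$$
We apply this for each pair of distinct levels, so the integral in $\tau'$ is taken first. Note that $\gamma=1+o(1)$ on $\mathcal G$.

**Case $\sigma<1$.** Fix a small $\epsilon>0$. Consider the pairs with $\epsilon\le|\log(\tau'/\tau)|\le1/\epsilon$ for which both $p$ and $p'$ lie in $\{|z|\le3\delta\tau\}$. On these pairs let $\hat k$ be $1-o(1)$ times the kernel between $(\tau,0)$ and $(\tau',0)$. Elsewhere let $\hat k=0$. The admissible levels $\xi'$ have measure $2+O(\delta)$, so
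$$Y/\varpi=2\int_{\epsilon\le|t|\le1/\epsilon}\mathcal K(t)(\cosh\beta t-1)\,dt+o(1).$$
By (3), $V/\varpi=2\mathsf A+o(1)$. For small $\epsilon$, (16) now follows from (5).

**Case $\sigma\ge1$.** Here $\beta=\frac52$. As $|p-p'|/\tau\to0$ and $f_\theta(P)/\tau\to0$, rescaling the orbit integrals gives
$$\tau^6k\sim c_2|p-p'|^{-2-\sigma},\qquad c_1\tau^6\langle Kd_i\rangle\sim\frac{3c_2}{\sigma\tau^2}|p-p'|^{-\sigma},\tag{17}$$
where $c_2=c_{8,s}\int_{\mathbb R^6}(1+|y|^2)^{-\lambda}dy$. For the second formula, note that each factor of the orbit is a $3$-sphere of squared radius $\sim\tau^2/2$, and that $c_{8,s}\int_{\mathbb R^6}y_1^2(1+|y|^2)^{-\lambda}dy=c_2/\sigma$.

Fix a small $\epsilon>0$ and $\xi_0\in(\xi_1,1)$ close to $1$. Put $D=Z(\xi)-Z(\xi')$. By (15) and (17), we may take
$$\hat k=0.99\,c_2(\tau\tau')^{-3}\big((\tau-\tau')^2+D^2\big)^{-1-\sigma/2}$$
for $|\xi|,|\xi'|\le\xi_0$ and $|\log(\tau'/\tau)|\le\epsilon$, and $\hat k=0$ otherwise. For $|\xi|\le\xi_0$ let
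$$S(P)=\frac{c_2}{\sigma\tau^2}\int_{-\xi_0}^{\xi_0}\int_{-\epsilon\tau}^{\epsilon\tau}(y^2+D^2)^{-\sigma/2}\,dy\,d\xi' .$$
Then $S\le C\varpi$, and $S\ge c\varpi$ for $|\xi|<\xi_1$.

With $y=\tau'-\tau$ and $t=y/\tau$, the weight appearing in $Y$ is
$$(1+t)^3-(1+t)^{1/2}=\tfrac52t+\tfrac{25}8t^2+O(t^3).$$
The linear term cancels by symmetry, up to an endpoint error. Integration by parts turns $y^2(y^2+D^2)^{-1-\sigma/2}$ into $\sigma^{-1}(y^2+D^2)^{-\sigma/2}$. All endpoint errors are $O_\epsilon(\tau^{-1-\sigma})=o(1)\varpi$.

Put $\epsilon_0=(1-\xi_0)^{1-\sigma/2}$. By (12), the levels $|\xi'|>\xi_0$ contribute at most $(C\epsilon_0+o(1))\varpi$ to $V$, at every point of $\mathcal G$. Since $0.99\cdot\frac{25}8>3.09$, for small $\epsilon$ and $|\xi|\le\xi_0$ we obtain
$$Y\ge3.08\,S-o(1)\varpi,\qquad V\le3.02\,S+(C\epsilon_0+o(1))\varpi.\tag{18}$$

It remains to treat points $P\in\mathcal G$ with $|\xi|>\xi_0$. Let $\ell=\tau/\log\tau$ if $\sigma=1$, and $\ell=\sqrt\tau$ if $\sigma>1$.

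Suppose first that $|f_\theta(P)-f_\theta(\tau,0)|>\ell$. Then the levels $|\xi'|\le\xi_0$ contribute at most $C\tau^{-2}\int_0^\tau(y+\ell)^{-\sigma}dy=o(1)\varpi$ to $V$. So $V\le(C\epsilon_0+o(1))\varpi$.

Otherwise, average $\varphi^2\le2(\varphi-\varphi')^2+2\varphi'^2$ over $|\tau'-\tau|\le\ell$, $|\xi'|\le\frac12$. There $|p-p'|\le C\ell$, so (1) gives
$$\varphi(P)^2\le C\ell^{1+\sigma}\int k(\varphi-\varphi')^2d\mu'+\frac C\ell\iint_{|\tau'-\tau|\le\ell}\varphi'^2\,d\tau'd\xi' .$$
We have $\varpi\ell^{1+\sigma}=o(1)$, and the levels $|\xi|>\xi_0$ have measure at most $2\epsilon_0+o(1)$. So these points contribute at most $o(1)\mathcal D(\varphi)+(C\epsilon_0+o(1))\int\varpi\varphi^2d\mu$ to $\int V\varphi^2d\mu$.

Combining these bounds with (18), using $|V|\le C\varpi$, and letting $\xi_0\to1$ proves (16).

Now fix $\kappa$ small. From (14), (16) and $|V|\le C\varpi$ we get
$$\mathcal D(\varphi)+\int(\Theta_z-V)\varphi^2d\mu\ge c\,\mathcal N(\varphi)+\int e(R)\,\partial_zh_R\,\varphi^2d\mu,\tag{19}$$
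where $\mathcal N(\varphi)=\mathcal D(\varphi)+\int\varpi\varphi^2d\mu$.

### Step 5. The energy estimate

Let $r_j=2^j\rho$. Define the shells $S_0=\{\tau<r_1\}$ and $S_j=\{r_j\le\tau<r_{j+1}\}$ for $j\ge1$. Fix $\lambda_*\in(\frac n2,\lambda)$ and put
$$\|\varphi\|_j^2=\varpi(r_j)\int_{S_j}\varphi^2d\nu,\quad A_j=\|\eta\|_j,\quad B_j=\sum_i2^{-\lambda_*|i-j|}A_i,\quad\mathcal E=\rho^ne(\rho).$$
By (11), it suffices to prove $\sum_jA_j^2\le C\mathcal E$.

Since $\varpi(r)\ge r^{-1-\sigma}$, we have $\int_{S_j}|\varphi|\,d\nu\le Cr_j^\lambda\|\varphi\|_j$. By (1), the far pairs in $S_i\times S_j$ with one point in $\mathcal G$ therefore satisfy
$$\iint k\,|\varphi_1||\varphi_2'|\,d\mu\,d\mu'\le C2^{-\lambda|i-j|}\|\varphi_1\|_i\|\varphi_2\|_j.\tag{20}$$
The same bound and the definition of $b$ give
$$\|b\|_j\le C_\delta\,e(r_j)^{1/2}B_j+C2^{-nj}\mathcal E^{1/2}.\tag{21}$$
Young's convolution inequality gives
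$$\sum_{j\le J+2}B_j^2\le CX_J,\qquad\text{where }X_J=\sum_{j\le J}A_j^2+B_J^2.\tag{22}$$

Let $\chi(\tau)$ equal $1$ for $\tau\le r_{J+1}$, equal $0$ for $\tau\ge r_{J+2}$, and be linear in between. Put $\Phi=\chi^2v/\gamma$ and $\varphi=\chi v/\sqrt\gamma$. Multiply (13) by $\chi^2v\,d\nu=\Phi\,d\mu$, which does not depend on $\theta$, and integrate.

We have $\eta=v+b-(b-\eta)_+$. Also $\mathcal D((b-\eta)_+,\Phi)\le0$, because the two functions are nonnegative and their product vanishes. Since $\Theta_z-V\ge-C\varpi$, we obtain
$$\int_0^1\Big[\mathcal D(v,\Phi)+\int(\Theta_z-V)\varphi^2d\mu\Big]d\theta\le\int_0^1\Big[|\mathcal D(b,\Phi)|+C\int\varpi b\Phi\,d\mu\Big]d\theta.\tag{23}$$

*The left side.* We have
$$\mathcal D(v,\Phi)=\mathcal D(\varphi)-\frac12\iint k\,vv'\Big(\frac\chi{\sqrt\gamma}-\frac{\chi'}{\sqrt{\gamma'}}\Big)^2d\mu\,d\mu' .$$
The last integrand is at most $Ck\,vv'(\chi-\chi')^2+Ck\,\varphi\varphi'(\gamma-\gamma')^2$. By (12) and (20), the first term integrates to at most $CB_J^2$. The second integrates to $o(1)\int\varpi\varphi^2d\mu$:

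- For far pairs, use $|\gamma-\gamma'|\le C\delta$ and (20).
- For near pairs and $\sigma<1$, use $|\gamma-\gamma'|\le C\min(\delta,|p-p'|/\tau)$. By (1), the integral of $k(\gamma-\gamma')^2$ in $P'$ is at most $C\delta^{1-\sigma}\varpi$.
- For near pairs and $\sigma\ge1$, we have $\gamma_0(t)=(1-t^2)^3$. So $|\gamma-\gamma'|\le C\delta|p-p'|/\tau$, and (12) applies.

*The right side.* On near pairs, $|b-b'|\le Cb\,|\tau-\tau'|/\tau$. By (12), the near part of $\mathcal D(\Phi)$ is at most $C\mathcal N(\varphi)$. Use Cauchy–Schwarz and (12) on near pairs, and (20) on far pairs. The bracket on the right of (23) is then at most
$$C\mathcal N(\varphi)^{1/2}\Big(\sum_{i\le J+2}\Big(\sum_j2^{-\lambda|i-j|}\|b\|_j\Big)^2\Big)^{1/2}\le C\mathcal N(\varphi)^{1/2}\big(\mathcal E+C_\delta e(\rho)X_J\big)^{1/2},$$
by (21) and (22).

Since $\partial_zh_R\ge c_R(1+|z|)^{-1-\vartheta}$ and $\vartheta<\bar\sigma$, we have $e(R)\partial_zh_R\ge M_J\varpi$ on $S_J$, where $M_J\to\infty$ as $J\to\infty$ for fixed $R$. Fix $\delta$ small and insert (19) into (23). This gives
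$$\sum_{j\le J}\|v\|_j^2+M_J\|v\|_J^2\le C\mathcal E+CB_J^2+C_\delta e(\rho)X_J .$$
Now use $A_j\le\|v\|_j+\|b\|_j$ together with (21) and (22). For large $\rho$ the term $C_\delta e(\rho)X_J$ can be absorbed, and
$$\sum_{j\le J}A_j^2+M_J\|v\|_J^2\le C(\mathcal E+B_J^2).\tag{24}$$

Finally, keep $R,\rho$ fixed and let $J\to\infty$. By (21) and (24), $A_J\le\epsilon_J(1+B_J)$ with $\epsilon_J\to0$. By (11), $A_j\le Cr_j^{n/2}$. Choose $\lambda_{**}\in(\frac n2,\lambda_*)$. For $t>0$ the number
$$A^{(t)}=\sup_j\frac{A_j}{1+t2^{\lambda_{**}j}}$$
is finite, and $B_J\le CA^{(t)}(1+t2^{\lambda_{**}J})$. Hence $A^{(t)}\le\max_{j\le J_0}A_j+1+\frac12A^{(t)}$, with $J_0$ independent of $t$.

Letting $t\to0$ shows that $(A_j)$ is bounded. Then $(B_J)$ is bounded, so $A_J\to0$, and so $B_J\to0$. Now (24) gives $\sum_jA_j^2\le C\mathcal E$. ∎

## 7. Monotone solutions

Part (b) of both theorems follows from part (a) and the next proposition, a nonlocal version of the theorem of [JM].

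**Proposition 8.** Suppose there is a nonconstant minimizer $v$ in $\mathbb R^n$ with $v(-x)=v(x)$. Then there is a minimizer $U(x,y)$ in $\mathbb R^n\times\mathbb R$ with $\partial_yU>0$ that is not one-dimensional.

*Proof.* By the strong maximum principle, $|v|<1$. Normalize $U_0(0)=v(0)$. Fix $R>1$ and let $\Omega=B_R\times\mathbb R$. For $L\ge0$, let $g_L(x,y)$ be the median of $U_0(y-L)$, $v(x)$ and $U_0(y+L)$.

*Existence.* Minimize $E$ in $B_R\times(-j,j)$ with exterior datum $g_L$. Since $U_0(y\pm L)$ are minimizers, truncating by them does not increase the energy. The data are uniformly Lipschitz, so the solutions are uniformly Hölder up to the boundary. Letting $j\to\infty$ gives a minimizer $U_L$ in $\Omega$ with datum $g_L$ and $U_0(y-L)\le U_L\le U_0(y+L)$.

*Uniqueness and monotonicity.* We use the sliding method of Berestycki and Nirenberg. Let $U,\tilde U$ be continuous solutions with this datum and these bounds. Put $D_t=\tilde U(x,y+t)-U(x,y)$ for $t\ge0$. Then $D_t\ge0$ outside $\Omega$, and $D_t\to0$ as $|y|\to\infty$. For $t\ge2L$, $D_t\ge0$ everywhere.

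Suppose $D_t\ge0$ for some $t>0$. Then $D_t>0$ in $\Omega$, by the strong maximum principle. So for $t'$ close to $t$, a negative minimum of $D_{t'}$ can occur only at a point $X\in\Omega$ with $|y|$ large or with $X$ close to $\partial\Omega$. Write $\mathcal LD_{t'}+c(X)D_{t'}=0$, with $c$ bounded. At a negative minimum,
$$c(X)+\int_{\Omega^c}K(X-X')\,dX'\le0 .$$
This fails for large $|y|$, where $c>0$. It also fails near $\partial\Omega$, where the integral is large.

Hence $D_t\ge0$ for all $t\ge0$. So $U_L$ is unique and strictly increasing in $y$ inside $\Omega$. By uniqueness, it is even in $x$, depends continuously on $L$, and equals $U_0(y)$ when $L=0$.

*The limit $L\to\infty$.* Any limit of $U_L$ is a monotone minimizer in $\Omega$ with datum $v$. Its limits $v^\pm$ as $y\to\pm\infty$ are minimizers in $\Omega$ independent of $y$. Cutting off competitors on long cylinders shows that $v^\pm$ minimize the $n$-dimensional energy in $B_R$ with datum $v$.

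Thus $v^\pm$ have the same energy as $v$, so they also minimize in $B_{2R}$, and so do $\max(v,v^\pm)$. These solutions agree in $B_{2R}\setminus B_R$. The strong maximum principle gives $v^\pm=v$. Therefore $U_L\to v$ locally uniformly.

*Choice of $L$.* Define $t_L$ by $U_L(0,t_L)=v(0)$, and put
$$d(L)=\max_{|x|\le1,\,|y|\le1}|U_L(x,t_L+y)-U_0(y)|,\qquad d_*=\min_\pm|U_0(\pm1)-U_0(0)|.$$
The function $d$ is continuous and $d(0)=0$. If $t_L\ge0$, then $U_L(0,t_L-1)\ge U_L(0,-1)$, and the right side tends to $U_0(0)$ as $L\to\infty$. The case $t_L\le0$ is symmetric. So $\liminf_{L\to\infty}d(L)\ge d_*$, and we can choose $L=L(R)$ with $d(L)=d_*/2$.

Let $R\to\infty$. A subsequence of $U_L(x,t_L+y)$ converges to a minimizer $U$ in $\mathbb R^{n+1}$ that is even in $x$ and nondecreasing in $y$. It satisfies
$$U(0,0)=U_0(0),\qquad\max_{|x|\le1,\,|y|\le1}|U-U_0|=d_*/2 .$$
In particular $U(0,1)>U(0,0)$, so $\partial_yU>0$ by the strong maximum principle.

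If $U$ were one-dimensional, evenness in $x$ would force it to depend on $y$ alone. Then (K2) would give $U=U_0(y)$, contradicting the last display. ∎

## References

- [BDG] E. Bombieri, E. De Giorgi, E. Giusti, *Minimal cones and the Bernstein problem*, Invent. Math. 7 (1969).
- [BFV] B. Barrios, A. Figalli, E. Valdinoci, *Bootstrap regularity for integro-differential operators and its application to nonlocal minimal surfaces*, Ann. Sc. Norm. Super. Pisa 13 (2014).
- [BNNS] L. Bronsard, R. Neumayer, M. Novack, A. Skorobogatova, *On the non-uniqueness of locally minimizing clusters via singular cones*, arXiv:2507.13995.
- [BS] F. Brock, A. Solynin, *An approach to symmetrization via polarization*, Trans. AMS 352 (2000).
- [CC] X. Cabré, E. Cinti, *Sharp energy estimates for nonlinear fractional diffusion equations*, Calc. Var. 49 (2014).
- [CLW] H. Chan, Y. Liu, J. Wei, *Existence and instability of deformed catenoidal solutions for fractional Allen–Cahn equation*, arXiv:1711.03215.
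- [CRS] L. Caffarelli, J.-M. Roquejoffre, O. Savin, *Nonlocal minimal surfaces*, Comm. Pure Appl. Math. 63 (2010).
- [CS] X. Cabré, Y. Sire, *Nonlinear equations for fractional Laplacians II*, Trans. AMS 367 (2015).
- [DDW] J. Dávila, M. del Pino, J. Wei, *Nonlocal s-minimal surfaces and Lawson cones*, J. Differential Geom. 109 (2018).
- [DFV] S. Dipierro, A. Farina, E. Valdinoci, *A three-dimensional symmetry result for a phase transition equation in the genuinely nonlocal regime*, Calc. Var. 57 (2018).
- [DKW] M. del Pino, M. Kowalczyk, J. Wei, *On De Giorgi's conjecture in dimension N ≥ 9*, Ann. of Math. 174 (2011).
- [DSV] S. Dipierro, J. Serra, E. Valdinoci, *Improvement of flatness for nonlocal phase transitions*, Amer. J. Math. 142 (2020).
- [DW] M. del Pino, J. Wei, *Minimality of the Simons cone and entire minimal graphs for the fractional perimeter*, arXiv:2612.00928.
- [FLS] R. Frank, E. Lenzmann, L. Silvestre, *Uniqueness of radial solutions for the fractional Laplacian*, Comm. Pure Appl. Math. 69 (2016).
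- [FS] A. Figalli, J. Serra, *On stable solutions for boundary reactions: a De Giorgi-type result in dimension 4+1*, Invent. Math. 219 (2020).
- [GQWZ] C. Gui, Z. Qian, J. Wei, M. Zhao, *Stability and exponent transitions for nonlocal Lawson cones*, arXiv:2612.03721.
- [HS] R. Hardt, L. Simon, *Area minimizing hypersurfaces with isolated singularities*, J. Reine Angew. Math. 362 (1985).
- [JM] D. Jerison, R. Monneau, *Towards a counter-example to a conjecture of De Giorgi in high dimensions*, Ann. Mat. Pura Appl. 183 (2004).
- [LS] S. Lee, L. Sarnataro, *A uniqueness theorem for Allen–Cahn global minimizers asymptotic to the Simons cone*, arXiv:2611.13435.
- [LWW] Y. Liu, K. Wang, J. Wei, *Global minimizers of the Allen–Cahn equation in dimension n ≥ 8*, J. Math. Pures Appl. 108 (2017).
- [P] G. Palatucci, *A singular Lawson cone minimizing the fractional perimeter in dimension seven*, arXiv:2611.33496.
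- [PSV] G. Palatucci, O. Savin, E. Valdinoci, *Local and global minimizers for a variational energy involving a fractional norm*, Ann. Mat. Pura Appl. 192 (2013).
- [S] O. Savin, *Rigidity of minimizers in nonlocal phase transitions*, Anal. PDE 11 (2018); part II, Anal. Theory Appl. 35 (2019).
- [Sil] L. Silvestre, *Regularity of the obstacle problem for a fractional power of the Laplace operator*, Comm. Pure Appl. Math. 60 (2007).
- [SiV] Y. Sire, E. Valdinoci, *Fractional Laplacian phase transitions and boundary reactions: a geometric inequality and a symmetry result*, J. Funct. Anal. 256 (2009).
- [SS] L. Simon, B. Solomon, *Minimal hypersurfaces asymptotic to quadratic cones in $\mathbb R^{n+1}$*, Invent. Math. 86 (1986).
- [SV] O. Savin, E. Valdinoci, *Γ-convergence for nonlocal phase transitions*, Ann. Inst. H. Poincaré C 29 (2012); *Density estimates for a variational model driven by the Gagliardo norm*, J. Math. Pures Appl. 101 (2014).
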